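\documentclass[10pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newcommand{\la}{\lambda}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\be}{\bar\eta}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\allowdisplaybreaks

\title[Fluctuations of dimensions under the Plancherel measure]{Difference operators and the fluctuations of dimensions under the Plancherel measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Vershik and Kerov conjectured in 1985 that minus the logarithm of the Plancherel measure of a random partition of $n$ is asymptotic to a constant multiple of $\sqrt n$. This was proved by Bufetov (Geom. Funct. Anal., 22\,:\,938--975, 2012). In this paper we determine the fluctuations. We prove that the logarithm of the dimension of a Plancherel random irreducible representation of $S_n$ is asymptotically Gaussian on the scale $n^{1/4}$, with an explicit variance. The proof adapts the difference operator technique of Han and Xiong to hook statistics which are not polynomial. It also gives the joint limit law of the dimension and the numbers of hooks of given lengths. As an application, we find the second term in the asymptotics of the number of irreducible representations needed to fill a given fraction of the regular representation.
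\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
This paper establishes a central limit theorem for the dimension of a random irreducible representation of the symmetric group, using the difference operator that Han and Xiong \cite{HX} introduced to study hook length identities. The principal statements are Theorems \ref{th:main1} and \ref{th:main2}.

We begin with the notation. A partition $\la$ of size $|\la|=n$ is viewed as a Young diagram. A box $\square=(i,j)$ has \emph{content} $c_\square=j-i$ and \emph{hook length} $h_\square$. Let $H_\la$ be the product of the hook lengths, and $N_t(\la)$ the number of boxes with hook length $t$. The irreducible representation of $S_n$ indexed by $\la$ has dimension $f_\la=n!/H_\la$, and the \emph{Plancherel measure} of $\la$ is $f_\la^2/n!$. We study the statistic
\[
Z(\la):=-\log\frac{f_\la^2}{n!}=2\sum_{\square\in\la}\log h_\square-\log n!.
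\]
Vershik and Kerov \cite{VK} showed that $Z$ lies between two positive multiples of $\sqrt n$ with probability tending to one, and they conjectured that $Z/\sqrt n$ converges. The conjecture was tested numerically in \cite{VP} and proved by Bufetov.

\begin{thm}[Bufetov \cite{Buf}]\label{th:buf}
There is a constant $\kappa>0$ such that $Z/\sqrt n\to\kappa$ in probability under the Plancherel measure.
\end{thm}

Mkrtchyan \cite{Mk} proved the analogous law of large numbers for Schur--Weyl measures. These results leave open the size and the law of the fluctuations of $Z$, and to our knowledge neither has been determined since. Kerov's central limit theorem \cite{IO} applies to polynomial functions of partitions, such as the hook power sums whose averages are studied in \cite{HX,Pan,St}. The theorem of Bogachev and Su \cite{BS} concerns the height of the diagram at a point. Neither applies to $Z$, whose fluctuations come from pairs of nearby steps along the whole boundary of the diagram. Pair statistics of this kind were treated for the continuous circular ensembles by Aguirre, Soshnikov and Sumpter \cite{ASS}.

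Write $\la^+$ for a partition obtained by adding one box to $\la$. The operator of Han and Xiong is $Dg(\la)=\sum_{\la^+}g(\la^+)-g(\la)$. It annihilates $1/H_\la$ \cite[Lemma 2.2]{HX}, so the numbers $p(\la,\la^+):=H_\la/H_{\la^+}$ sum to one.

\begin{defi}
For a function $g$ of partitions, let
\[
\DD g(\la):=H_\la\,D\Bigl(\frac{g(\la)}{H_\la}\Bigr)=\sum_{\la^+}p(\la,\la^+)\bigl(g(\la^+)-g(\la)\bigr).
\]
\end{defi}

We take two ideas from \cite{HX}. A sum over hook lengths is a quadratic expression in an exponential sum over the corners of $\la$, and averages at different sizes are compared by telescoping $\DD$. In \cite{HX} the telescoping terminates because a power of $\DD$ vanishes. For $Z$ we use an inequality in place of this vanishing: $\DD$ shrinks the standard deviation of quadratic statistics by a factor of order $\sqrt n$ (Theorem \ref{th:D}).

For $0<k\le\pi$ and $t\ge1$ define
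\[
\omega(k):=\frac1k+\sum_{l\ge1}\Bigl(\frac1{2\pi l+k}+\frac1{2\pi l-k}-\frac1{\pi l}\Bigr),
\qquad \omega_t(k):=\frac{1-\cos tk}{\pi}.
\]
Note that $\omega(k)=1/k+O(k^2)$. For a function $\nu$ on $(0,\pi]$ put
\begin{align*}
M(\nu)&:=\frac4\pi\int_0^\pi\nu(k)\sin\frac k2\,dk,\\
V(\nu)&:=\frac8\pi\iint_{0<k<k'<\pi}\bigl(\nu(k)-\nu(k')\bigr)^2\Bigl(1-\cos\frac k2\Bigr)\sin\frac{k'}2\,dk\,dk'.
\end{align*}
We can now state the two main theorems. In both, $\la$ is a Plancherel random partition of $n$, and $n\to\infty$.

\begin{thm}\label{th:main1}
Let
\[
\kappa=\frac{8\log2\pi}{\pi^2}+\frac{16}{\pi^2}\sum_{h\ge1}\frac{\log h}{4h^2-1}=1.877\ldots
\qquad\text{and}\qquad \sigma^2=V(\omega)>0.
\]
Then
\[
\frac{Z(\la)-\kappa\sqrt n}{n^{1/4}}\longrightarrow\mathcal N(0,\sigma^2)
\]
in distribution. Moreover, $\E Z=\kappa\sqrt n+o(n^{1/4})$ and $\Var Z\sim\sigma^2\sqrt n$.
\end{thm}

Thus $\log f_\la$ is asymptotically normal with mean $\frac12\log n!-\frac\kappa2\sqrt n$ and variance $\frac{\sigma^2}4\sqrt n$. A rough quadrature gives $\sigma^2\approx0.37$. We do not obtain a rate of convergence.

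\begin{thm}\label{th:main2}
Let $a,b_1,\dots,b_r$ be real numbers, and set
\[
X=aZ+\sum_{t=1}^rb_tN_t,\qquad \nu=a\omega+\sum_{t=1}^rb_t\omega_t.
\]
Then $(X-M(\nu)\sqrt n)/n^{1/4}$ converges to $\mathcal N(0,V(\nu))$ in distribution, and its first two moments converge. Hence $Z,N_1,\dots,N_r$ are jointly asymptotically Gaussian, with a nondegenerate covariance matrix.
\end{thm}

We mention two applications. Let $m_n(\varepsilon)$ be the least number of irreducible representations of $S_n$ whose isotypic components fill at least a fraction $\varepsilon$ of the regular representation. Theorem \ref{th:buf} gives $\log m_n(\varepsilon)\sim\kappa\sqrt n$ for all $0<\varepsilon<1$. The dependence on $\varepsilon$ appears in the next term.

\begin{cor}\label{cor:count}
Let $\Phi$ be the standard normal distribution function. For $0<\varepsilon<1$,
\[
\log m_n(\varepsilon)=\kappa\sqrt n+\sigma\,\Phi^{-1}(\varepsilon)\,n^{1/4}+o(n^{1/4}).
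\]
\end{cor}

The statistic $N_1$ counts the distinct parts of $\la$. Its first order behaviour goes back to the local limit theorem of Borodin, Okounkov and Olshanski \cite{BOO}.

\begin{cor}\label{cor:corners}
The number of distinct parts of a Plancherel random partition of $n$ is asymptotically normal, with mean $\frac{32}{3\pi^2}\sqrt n+o(n^{1/4})$ and variance asymptotic to
\[
\Bigl(\frac{8192}{225\pi^3}-\frac{32}{3\pi^2}\Bigr)\sqrt n.
\]
\end{cor}

In Section \ref{sec:hooks} we express $X$ through the corners of $\la$. In Section \ref{sec:D} we study $\DD$ under the Poissonized Plancherel measure. There $X$ splits into a constant, a linear term and a quadratic term. The first two are handled in Section \ref{sec:linear}, and the third in Section \ref{sec:quadratic}. In Section \ref{sec:telescope} we return to fixed size by a telescoping sum and prove the main theorems. The corollaries are derived in Section \ref{sec:app}.

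Throughout, $X$ and $\nu$ are as in Theorem \ref{th:main2}. The letter $C$ denotes constants that depend at most on $a,b_1,\dots,b_r$, unless stated otherwise. We abbreviate $s=\sin(k/2)$.

\section{Hook lengths and corners}\label{sec:hooks}
This section rewrites $X$ as an integral of a quadratic function of the corners.

Let $\Z'=\Z+\frac12$, and let $\eta_x$ $(x\in\Z')$ be the indicator of $S(\la)=\{\la_l-l+\frac12:l\ge1\}$. Adding a box of content $j$ moves one point of $S(\la)$ from $j-\frac12$ to $j+\frac12$. It is classical that
\begin{equation}\label{eq:Nt}
N_t=\sum_{x\in\Z'}\eta_x(1-\eta_{x-t}).
\end{equation}
Let $x_p$ and $y_p$ be the contents of the addable and the removable boxes of $\la$. Define
\[
F_\la(k):=\sum_pe^{ikx_p}-\sum_pe^{iky_p}=\sum_{j\in\Z}(\eta_{j-1/2}-\eta_{j+1/2})e^{ikj}.
\]
The second identity below is the trigonometric form of the computation in \cite[Section 7]{HX}.

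\begin{lem}\label{lem:corner}
For every partition $\la$,
\begin{align}
F_\la(k)&=1-4s^2\sum_{\square\in\la}e^{ikc_\square}=1+2is\sum_{x\in\Z'}(\eta_x-\mathbf 1_{x<0})e^{ikx},\label{eq:F}\\
|F_\la(k)|^2&=1-8s^2\sum_{\square\in\la}\cos kh_\square.\label{eq:F2}
\end{align}
\end{lem}
\begin{proof}
Both identities hold for $\la=\emptyset$. When a box of content $j$ is added, each of the three expressions in \eqref{eq:F} changes by $-4s^2e^{ikj}$. By \cite[Lemma 6.2]{HX}, for an even function $g$ the sum $\sum_\square g(h_\square)$ changes by
\[
g(1)-g(0)+\sum_pg(j-x_p)-\sum_pg(j-y_p).
\]
For $g(h)=\cos kh$ this equals $\Re(e^{-ikj}F_\la)-2s^2$. Meanwhile $|F_\la|^2$ changes by $-8s^2\Re(e^{-ikj}F_\la)+16s^4$. This proves \eqref{eq:F2} by induction.
\end{proof}

We shall use Frullani's integral
\begin{equation}\label{eq:frullani}
\int_0^\infty(\cos k-\cos kx)\frac{dk}k=\log|x|\qquad(x\ne0).
\end{equation}

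\begin{lem}\label{lem:fold}
For every integer $h\ge1$,
\begin{equation}\label{eq:fold}
\lim_{\epsilon\to0}\Bigl(\int_\epsilon^\pi\omega(k)\cos kh\,dk-\int_\epsilon^\infty\cos kh\,\frac{dk}k\Bigr)=0.
\end{equation}
Consequently,
\begin{equation}\label{eq:X}
X=\int_0^\pi\Bigl(\nu(k)\frac{|F_\la(k)|^2-1}{4s^2}+2a|\la|\,\omega(k)\cos k\Bigr)dk-a\log|\la|!.
\end{equation}
\end{lem}
\begin{proof}
Fold the intervals $(2\pi l-\pi,2\pi l+\pi)$ onto $(0,\pi)$. The constants $1/(\pi l)$ in $\omega$ contribute nothing, because $\int_0^\pi\cos kh\,dk=0$. This gives \eqref{eq:fold}. Together with \eqref{eq:frullani} it yields
\[
\log h=\int_0^\pi\omega(k)(\cos k-\cos kh)\,dk.
\]
Also $\mathbf 1_{h=t}=-2\int_0^\pi\omega_t(k)\cos kh\,dk$. Sum over the boxes of $\la$ and apply \eqref{eq:F2}.
\end{proof}

\section{The difference operator and the Poissonized measure}\label{sec:D}
Here we describe how $\DD$ acts in an orthonormal basis. The outcome is Theorem \ref{th:D}.

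Let $R\ge2$ and $\theta=R^2$. Until the end of Section \ref{sec:quadratic}, $\E$ and $\Var$ refer to the \emph{Poissonized Plancherel measure}
\[
\mathbb P_\theta(\la)=e^{-\theta}\theta^{|\la|}/H_\la^2.
\]
It is the Plancherel measure with a size drawn from the Poisson law of mean $\theta$.

We need the following facts on Bessel functions \cite{Wat}. For $z>0$ we have $|J_0(z)|,|J_1(z)|\le z^{-1/2}$ and $\sum_{l\in\Z}J_l(z)^2=1$, and
\begin{equation}\label{eq:B}
B(z):=\sum_{l\ge1}lJ_l(z)^2=\frac{z^2}2\bigl(J_0^2+J_1^2\bigr)(z)-\frac z2(J_0J_1)(z)=\frac z\pi+O(\min(z,1)).
\end{equation}
Cauchy's estimate $|J_l(2R)|\le e^{2R\sinh\tau-|l|\tau}$, with $\tau=R^{-1/3}$, gives
\begin{equation}\label{eq:tail}
|J_l(2R)|\le C\exp\bigl(-(|l|-2R)R^{-1/3}\bigr).
\end{equation}

Next we recall the infinite wedge description of $\mathbb P_\theta$ from \cite{Ok}. On the Hilbert space with orthonormal basis $|\la\rangle$, let $\alpha_{-1}|\la\rangle=\sum_{\la^+}|\la^+\rangle$, and let $\alpha_1$ be its adjoint. Then $[\alpha_1,\alpha_{-1}]=1$. The unitary operator $\UU=e^{R(\alpha_{-1}-\alpha_1)}$ sends $|\emptyset\rangle$ to the vector $\Omega$ with coordinates $\Omega(\la)=\mathbb P_\theta(\la)^{1/2}$.

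Identify $|\la\rangle$ with the wedge product of the vectors $\delta_x\in\ell^2(\Z')$, $x\in S(\la)$. Then $\UU$ is induced by $\delta_q\mapsto\varphi_q$, where $\varphi_q(x)=J_{x-q}(2R)$. Hence $S(\la)$ is a determinantal process, whose kernel is the orthogonal projection
\[
K(x,y)=\sum_{q<0}\varphi_q(x)\varphi_q(y)
\]
(see also \cite{BOO,Joh}). Put $\be_x=\eta_x-K(x,x)$.

For a function $g$ of polynomial growth in $|\la|$, define
\[
\hat g:=\UU^{-1}(g\Omega),\qquad\text{so that}\qquad \E g=\hat g(\emptyset),\quad \E|g|^2=\sum_\mu|\hat g(\mu)|^2.
\]
This is the expansion of $g$ in the Charlier symmetric functions of Olshanski \cite{Ols}.

The \emph{rank} of $\mu$ is the side of its Durfee square. It is the number of positive points of $S(\mu)$, called particles, and also the number of negative points outside $S(\mu)$, called holes. Let $f$ be a bounded function on $\Z'$. Under $g\mapsto\hat g$, multiplication by $\sum_xf(x)\be_x$ becomes the normally ordered operator
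\begin{equation}\label{eq:second}
\sum_{p,q\in\Z'}\langle\varphi_p,f\varphi_q\rangle:\!\psi_p\psi_q^*\!:,
\end{equation}
where $\psi_p$ inserts the point $p$ and $\psi_q^*$ deletes the point $q$. The terms with $p>0>q$ create a particle and a hole, and those with $q>0>p$ annihilate such a pair. The others move one particle or one hole. Therefore, if $g$ is a polynomial of degree at most $d$ in the $\eta_x$, or an $L^2$ limit of such polynomials, then $\hat g$ is supported on partitions of rank at most $d$.

\begin{thm}\label{th:D}
Let $g$ be a real function of polynomial growth.
\begin{enumerate}
\item[(i)] If $\hat g$ is supported on partitions of rank at most $2$, then
\[
\E(\DD g)^2\le\frac{20}\theta\Var g.
\]
\item[(ii)] If $g(\la)=\sum_{\square\in\la}v(c_\square)$, then
\[
\Var g\le R\sum_{j\in\Z}v(j)^2K(j-\tfrac12,j+\tfrac12).
\]
\end{enumerate}
\end{thm}
\begin{proof}
(i) Since $\Omega(\la^+)=R\,p(\la,\la^+)\Omega(\la)$, we have $(\alpha_1-R)(g\Omega)=R\,(\DD g)\Omega$. As $\UU^{-1}(\alpha_1-R)\UU=\alpha_1$, it follows that
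\[
\widehat{\DD g}(\mu)=\frac1R\sum_{\mu^+}\hat g(\mu^+).
\]
A partition of rank at most $2$ has at most $5$ addable and at most $4$ removable boxes, and $\mu^+$ is never empty. The Cauchy--Schwarz inequality gives the claim.

(ii) Let $\mathsf N$ be multiplication by the size. Then $\UU\mathsf N\UU^{-1}=\mathsf N-R(\alpha_1+\alpha_{-1})+R^2$. This symmetric operator annihilates $\Omega$, and its off-diagonal entries are $-R$ on the edges of Young's lattice and $0$ elsewhere. Thus
\[
\Var g\le\sum_\mu|\mu|\,\hat g(\mu)^2=R\sum_{\la}\sum_{\la^+}\Omega(\la)\Omega(\la^+)\bigl(g(\la^+)-g(\la)\bigr)^2.
\]
The sum of $\Omega(\la)\Omega(\la^+)$ over the edges of content $j$ is $\langle\Omega,\psi_{j+1/2}\psi^*_{j-1/2}\Omega\rangle=K(j-\frac12,j+\frac12)$.
\end{proof}

Part (ii) is the Poincar\'e inequality for the stationary dynamics of Borodin and Olshanski \cite{BO}.

We now compute the first two moments of $F_\la(k)$; compare the operator formalism of \cite{OP}. For $|k|\le\pi$ put $z_k=4R\sin(k/2)$. Graf's addition formula reads
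\begin{equation}\label{eq:graf}
A_k(p,q):=\sum_xe^{ikx}\varphi_p(x)\varphi_q(x)=i^{p-q}e^{ik(p+q)/2}J_{p-q}(z_k).
\end{equation}
Since $\E(\eta_{j-1/2}-\eta_{j+1/2})=J_j(2R)^2$, we get
\[
m(k):=\E F_\la(k)=J_0(z_k).
\]
By \eqref{eq:F},
\[
G(k):=\sum_xe^{ikx}\be_x=\frac{F_\la(k)-m(k)}{2is}.
\]
By \eqref{eq:second}, the vector $\widehat{G(k)}$ is supported in rank one. Up to signs independent of $k$, its coordinates are the $A_k(p,q)$ with $p>0>q$. Summing first over the $l$ pairs with $p-q=l$, we obtain
\begin{equation}\label{eq:Gamma}
\Gamma(k,k'):=\E\,G(k)\overline{G(k')}=\sum_{l\ge1}J_l(z_k)J_l(z_{k'})\frac{\sin(l\xi/2)}{\sin(\xi/2)},\qquad\xi=k-k'.
\end{equation}
In particular, $\Gamma(k,k)=B(|z_k|)\le CR|k|$.

\section{The constant term and the linear term}\label{sec:linear}
In this section we show that all the fluctuations come from a quadratic term, which also carries the mean.

It is convenient to replace $X$ by
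\begin{equation}\label{eq:Y}
Y:=X+a\bigl(\log|\la|!-|\la|\log\theta+\theta\bigr).
\end{equation}
For $X=Z$ we have $Y=-\log\mathbb P_\theta(\la)$. Substitute $F_\la=m+(F_\la-m)$ and $|\la|=\theta+(|\la|-\theta)$ into \eqref{eq:X}, and use \eqref{eq:F} for the cross term. This gives
\begin{equation}\label{eq:split}
Y=c_R+(L-\E L)+T_\nu,\qquad L=\sum_{\square\in\la}v(c_\square),
\end{equation}
where
\begin{align*}
T_\nu&=\int_0^\pi\nu(k)|G(k)|^2dk,\\
v(j)&=2\int_0^\pi\bigl(a\,\omega(k)\cos k-\nu(k)m(k)\cos kj\bigr)dk-2a\log R,\\
c_R&=\int_0^\pi\Bigl(\nu(k)\frac{m(k)^2-1}{4s^2}+2a\theta\,\omega(k)\cos k\Bigr)dk-a(\theta\log\theta-\theta).
\end{align*}

\begin{lem}\label{lem:mean}
We have $\E Y=M(\nu)R+O(\log R)$.
\end{lem}
\begin{proof}
By \eqref{eq:B} and the bound $|\nu(k)|\le C/k$,
\[
\E T_\nu=\int_0^\pi\nu(k)B(z_k)\,dk=M(\nu)R+O(\log R).
\]
It remains to show that $c_R=O(\log R)$. Since $\omega_t(k)=O(k^2)$, each $\omega_t$ contributes $O(1)$. So we may assume $X=Z$.

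Let $\beta(z)=2(1-J_0(z)^2)/z^2$. Then $\beta(z)=1+O(z^2)$ at $0$, $\beta(z)=O(z^{-2})$ at $\infty$, and
\[
\frac{c_R}{2R^2}=\int_0^\pi\omega(k)\bigl(\cos k-\beta(z_k)\bigr)dk-\log R+\frac12.
\]
Put $\tilde\omega(k)=\frac12\cot\frac k2$, so that $\tilde\omega(k)\,dk=dz_k/z_k$ and $\omega-\tilde\omega=O(k)$. Then $\int_0^\pi(\omega-\tilde\omega)\beta(z_k)\,dk=O(R^{-2}\log R)$. Up to an error of this size, the integral in the last display equals
\[
\int_0^\pi\bigl(\omega(k)\cos k-\tilde\omega(k)\bigr)dk+\int_0^{4R}\bigl(1-\beta(z)\bigr)\frac{dz}z=\log R+\mathrm{const}+O(R^{-2}).
\]
Hence $c_R=cR^2+O(\log R)$ for some constant $c$.

Now $\E Y$ is the Shannon entropy of $\mathbb P_\theta$. It is nonnegative, and it is $O(R)$ because $n$ has at most $e^{3\sqrt n}$ partitions. Since $\E T_\nu=O(R)$, we conclude that $c=0$.
\end{proof}

\begin{lem}\label{lem:linear}
We have $\Var L=O(R^{4/5})$.
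\end{lem}
\begin{proof}
Let $u(j)=\operatorname{arccosh}(|j|/2R)$ for $|j|>2R$, and $u(j)=0$ otherwise. Averaging \eqref{eq:frullani} over $x=j-2R\cos\vartheta$ gives the logarithmic potential of the arcsine law:
\[
\int_0^\infty\bigl(\cos k-J_0(2Rk)\cos kj\bigr)\frac{dk}k=\frac1\pi\int_0^\pi\log|j-2R\cos\vartheta|\,d\vartheta=\log R+u(j).
\]
Together with \eqref{eq:fold} for $h=1$, this shows that
\[
v(j)=2a\,u(j)+e(j),\qquad e(j)=2\int_0^\infty d(k)\cos kj\,dk,
\]
where $d(k)=aJ_0(2Rk)/k-\mathbf 1_{k\le\pi}\,\nu(k)m(k)$.

For $k\le\pi$ we have $0\le2Rk-z_k\le CRk^3$ and $\nu(k)=a/k+O(k^2)$. The bounds on $J_0$ and $J_0'=-J_1$ therefore give
\[
|d(k)|\le C\min\bigl(R^{1/2}k^{3/2},R^{-1/2}k^{-3/2}\bigr)+CR^{-1/2}.
\]
So the norm of $d$ in $L^2(0,\pi)$ is $O(R^{-1/6})$. For $l\ge1$, its norm in $L^2(l\pi,l\pi+\pi)$ is $O(R^{-1/2}l^{-3/2})$. By Bessel's inequality on each of these intervals,
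\[
\sum_{j\in\Z}e(j)^2=O(R^{-1/3}).
\]

Next, $u(j)^2\le(|j|-2R)/R$ for $|j|>2R$. Thus the sum of $u(j)^2$ over $|j|\le2R+R^{2/5}$ is $O(R^{-1/5})$. For the remaining $j$ we use
\[
K(j-\tfrac12,j+\tfrac12)=\sum_{l\ge j}J_l(2R)J_{l+1}(2R)=-\sum_{l<j}J_l(2R)J_{l+1}(2R).
\]
By \eqref{eq:tail}, these $j$ contribute less than any power of $1/R$ to $\sum_ju(j)^2K(j-\frac12,j+\frac12)$. Since $|K|\le1$, Theorem \ref{th:D}(ii) completes the proof.
\end{proof}

\section{The quadratic term}\label{sec:quadratic}
The goal of this section is the Poissonized form of Theorem \ref{th:main2}.

\begin{thm}\label{th:poisson}
As $R\to\infty$, the variable $(Y-M(\nu)R)/\sqrt R$ converges to $\mathcal N(0,V(\nu))$ in distribution, and its first two moments converge.
\end{thm}

The difficulty is the singularity of $\omega$ at $k=0$, which corresponds to long hooks. We first bound the variance of $T_\chi=\int_0^\pi\chi(k)|G(k)|^2dk$ for a general real function $\chi$. Let
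\[
I_j=(2^{-j-1}\pi,2^{-j}\pi],\qquad\|\chi\|_*:=\sum_{j\ge0}2^{-3j/2}\sup_{I_j}|\chi|.
\]
Note that $\|\omega\|_*<\infty$.

\begin{lem}\label{lem:Gamma}
For $0<\delta\le\pi$ and $|k|\le\delta$,
\[
\int_{-\delta}^\delta\Gamma(k,k')^2dk'\le CR\delta^2.
\]
\end{lem}
\begin{proof}
Let $|k'|\le\delta$ and $\xi=k-k'$. The Cauchy--Schwarz inequality and \eqref{eq:Gamma} give
\begin{equation}\label{eq:easy}
|\Gamma(k,k')|\le CR\delta\qquad\text{and}\qquad|\Gamma(k,k')|\le|\sin(\xi/2)|^{-1}.
\end{equation}
These bounds suffice when $\delta\ge1$. Assume $\delta<1$. Write $z=z_k$ and $z'=z_{k'}$, and set
\[
w_l=J_{l+1}(z)J_l(z')-J_l(z)J_{l+1}(z'),\qquad s_l=\frac{\sin(l\xi/2)}{l\sin(\xi/2)}.
\]
The three-term recurrence yields $w_l-w_{l-1}=2l(1/z-1/z')J_l(z)J_l(z')$. Summing \eqref{eq:Gamma} by parts, we get
\[
\Gamma(k,k')=\frac{zz'}{2(z'-z)}\Bigl(-w_0+\sum_{l\ge1}(s_l-s_{l+1})w_l\Bigr).
\]
Here $|w_0|\le2|zz'|^{-1/2}$, $\sum_l|w_l|\le2$ and $|s_l-s_{l+1}|\le C|\xi|$. Also $|z|,|z'|\le2R\delta$ and $|z-z'|\ge R|\xi|$. Hence $|\Gamma(k,k')|\le C(\delta/|\xi|+R\delta^2)$. Combining this with \eqref{eq:easy}, we obtain
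\[
|\Gamma(k,k')|\le C\min\Bigl(R\delta,\frac\delta{|\xi|}\Bigr)+C\min\Bigl(R\delta^2,\frac1{|\xi|}\Bigr).
\]
The square of each term has integral $O(R\delta^2)$ over $\xi\in\mathbb R$.
\end{proof}

\begin{lem}\label{lem:var}
We have $\Var T_\chi\le CR\,\|\chi\|_*^2$.
\end{lem}
\begin{proof}
By the triangle inequality, it suffices to prove $\Var T_\chi\le CR\delta^3$ when $|\chi|\le1$ and $\chi$ vanishes outside $(0,\delta]$. Extend $\chi$ evenly, so that
\[
T_\chi=\frac12\int_{-\delta}^\delta\chi(k)G(k)G(-k)\,dk.
\]
The variance is the sum of the squared norms of the parts of $\hat T_\chi$ of ranks one and two. To compute them we apply the operator \eqref{eq:second}, with $f(x)=e^{ikx}$, to $\widehat{G(-k)}$. Below, $A_k$ denotes the matrix \eqref{eq:graf} restricted to $p>0>q$.

The part of rank one arises by moving the particle or the hole. These operations multiply $A_{-k}$ on the left or on the right by a submatrix of a unitary matrix. Thus the rank one part of $\hat T_\chi$ has norm at most
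\[
\int_{-\delta}^\delta\Gamma(k,k)^{1/2}dk\le C(R\delta^3)^{1/2}.
\]

The part of rank two arises by creating a second pair. Its coordinate at particles $\{p_1,p_2\}$ and holes $\{q_1,q_2\}$ is a signed sum of four entries of the tensor $\frac12\int\chi(k)A_k\otimes A_{-k}\,dk$. Each entry occurs in at most one coordinate. So the squared norm of this part is at most
\[
\Bigl\|\int_{-\delta}^\delta\chi(k)A_k\otimes A_{-k}\,dk\Bigr\|^2=\int_{-\delta}^\delta\int_{-\delta}^\delta\chi(k)\chi(k')\Gamma(k,k')^2dk\,dk'.
\]
By Lemma \ref{lem:Gamma}, this is at most $CR\delta^3$.
\end{proof}

In the next two lemmas $\chi$ is a fixed cosine polynomial, and constants may depend on it. Then $w(l)=\int_0^\pi\chi(k)\cos kl\,dk$ vanishes for $|l|$ larger than some $l_0$, and
\[
T_\chi=\sum_{x\in\Z'}g_x,\qquad g_x=\sum_{|l|\le l_0}w(l)\,\be_x\be_{x+l}.
\]
Let $I=\Z'\cap[-3R,3R]$ and $T'=\sum_{x\in I}g_x$. By \eqref{eq:tail}, $T_\chi-T'\to0$ in $L^2$.

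We use Wick's formula, in which the points need not be distinct:
\begin{equation}\label{eq:wick}
\E\,\be_{x_1}\cdots\be_{x_d}=\sum_\tau\operatorname{sgn}(\tau)\prod_{j=1}^d\bigl(K(x_j,x_{\tau(j)})-\mathbf 1_{j>\tau(j)}\mathbf 1_{x_j=x_{\tau(j)}}\bigr).
\end{equation}
The sum is over the permutations $\tau$ of $\{1,\dots,d\}$ without fixed points. The graph estimate in the next proof is a simple case of the bounds of Mingo and Speicher \cite{MS}.

\begin{lem}\label{lem:cum}
For each fixed $d$, the $d$-th cumulant of $T'$ is $O(R)$.
\end{lem}
\begin{proof}
Apply \eqref{eq:wick} to $\be_{x_1}\be_{x_1+l_1}\cdots\be_{x_d}\be_{x_d+l_d}$. Regard the two factors with the same $x_j$ as one vertex. Each $\tau$ then defines a directed graph on $d$ vertices, all of in-degree and out-degree two, and the cumulant retains the connected graphs. It is therefore a linear combination, independent of $R$, of finitely many sums
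\[
\sum_{x_1,\dots,x_d\in I}\ \prod_{e=(j\to j')}K_e(x_j,x_{j'}).
\]
Each $K_e$ is an $I\times I$ submatrix of a translate of $K$ or $K-1$, so it has operator norm at most one.

The graph has an Euler circuit, which visits every vertex twice. Give the two visits to vertex $j$ separate summation variables $x_j,x_j'$, and insert
\[
\mathbf 1_{x_j=x_j'}=\frac1{2\pi}\int_0^{2\pi}e^{i\vartheta_j(x_j-x_j')}d\vartheta_j.
\]
The sum becomes an average of traces of products of the matrices $K_e$ and diagonal unitary matrices. Every such trace has modulus at most $|I|$.
\end{proof}

\begin{lem}\label{lem:limit}
We have $\Var T'/R\to V(\chi)$ as $R\to\infty$.
\end{lem}
\begin{proof}
Since $K$ is a projection,
\[
\sum_{x,y}K(x,y)^2\bigl(1-\cos k(x-y)\bigr)=\Gamma(k,k)\le CRk.
\]
Averaging over $0\le k\le2/\Lambda$ gives $\sum_{|x-y|>\Lambda}K(x,y)^2\le CR/\Lambda$ for $\Lambda\ge1$. If $|x-y|>2l_0$, then \eqref{eq:wick} shows that
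\[
|\Cov(g_x,g_y)|\le C\sum_{|l|,|l'|\le l_0}K(x+l,y+l')^2.
\]
Hence, for large $\Lambda$, the pairs with $|x-y|>\Lambda$ contribute $O(R/\Lambda)$ to $\Var T'$.

For the other pairs we use the local limit theorem of \cite{BOO}. If $x/R\to2\cos\phi$ with $0<\phi<\pi$, then for fixed integers $l,l'$,
\[
K(x+l,x+l')\longrightarrow\frac1{2\pi}\int_{-\phi}^\phi e^{ip(l-l')}dp.
\]
If $|x|/R$ tends to a limit larger than $2$, then $g_x\to0$ in $L^2$ by \eqref{eq:tail}. By bounded convergence,
\begin{equation}\label{eq:local}
\frac{\Var T'}R\longrightarrow\int_0^\pi2\sin\phi\ \Sigma_\phi\,d\phi,
\end{equation}
where $\Sigma_\phi=\sum_y\Cov(g_x,g_y)$ is computed for the limiting sine kernel.

To evaluate $\Sigma_\phi$, work on $\Z/N\Z$ with the projection onto the characters $e^{ipx}$, $|p|\le\phi$. Its kernel tends to the sine kernel, and it is bounded by the reciprocal of the cyclic distance. So the argument above shows that $\Var(\sum_xg_x)/N\to\Sigma_\phi$. On the cycle,
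\[
\sum_xg_x=\frac\pi N\sum_{k\in2\pi\Z/N}\chi(k)G(k)G(-k),
\]
where $k$ is taken modulo $2\pi$ and $G(k)$ shifts one occupied momentum by $k$. The total momentum is preserved, so there is no part of rank one. The state with holes $p_1,p_2$ and particles $p_3$ and $p_4=p_1+p_2-p_3$ has coefficient
\[
\pm\frac{2\pi}N\bigl(\chi(p_3-p_1)-\chi(p_3-p_2)\bigr).
\]
Each such state corresponds to four ordered triples $(p_1,p_2,p_3)$. Thus
\[
\Sigma_\phi=\frac1{8\pi}\int\bigl(\chi(p_3-p_1)-\chi(p_3-p_2)\bigr)^2dp_1\,dp_2\,dp_3,
\]
integrated over the part of the torus where $\cos p_1,\cos p_2>\cos\phi>\cos p_3,\cos p_4$.

Substitute $(p_1,p_2,p_3,p_4)=(c+u,c-u,c+u',c-u')$, which preserves the Haar measure. By symmetry we may take $u,u'\in[0,\pi]$ and multiply by $4$. The integration over $\phi$ in \eqref{eq:local} produces the factor
\[
2\Bigl((\cos u-\cos u')\cos c-(\sin u+\sin u')|\sin c|\Bigr)_+.
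\]
Its integral over $c$ is $8\sin\frac{u+u'}2\bigl(1-\cos\frac{u-u'}2\bigr)$. Finally put $k=|u-u'|$ and $k'=\min(u+u',2\pi-u-u')$. This map covers $\{0<k<k'<\pi\}$ four times, with $du\,du'=\frac12dk\,dk'$. The total constant is $\frac1{8\pi}\cdot4\cdot8\cdot4\cdot\frac12=\frac8\pi$, so the limit is $V(\chi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:poisson}]
Let $\chi$ be a cosine polynomial. By Lemmas \ref{lem:cum} and \ref{lem:limit}, the variance of $(T'-\E T')/\sqrt R$ tends to $V(\chi)$ and its higher cumulants tend to zero. Hence $(T_\chi-\E T_\chi)/\sqrt R$ converges to $\mathcal N(0,V(\chi))$, together with its variance.

The function $\nu$ is a limit of cosine polynomials in the norm $\|\cdot\|_*$. To see this, replace $\nu$ by $\nu(\delta)$ on $[0,\delta]$, at a cost $O(\delta^{1/2})$, and apply the Weierstrass theorem. Moreover, $V^{1/2}$ is a seminorm, and
\[
V(\chi)\le C\int_0^\pi k^2\chi(k)^2dk\le C\|\chi\|_*^2.
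\]
Lemma \ref{lem:var} is uniform in $R$, so the convergence extends to $T_\nu$. Now apply \eqref{eq:split} and Lemmas \ref{lem:mean} and \ref{lem:linear}.
\end{proof}

\section{Telescoping sums and fixed size}\label{sec:telescope}
We now remove the Poissonization and prove Theorems \ref{th:main1} and \ref{th:main2}. Since $Z$ is not monotone in $\la$, the usual monotonicity argument is not available. We use $\DD$ instead.

Let $\emptyset=\la^0\subset\la^1\subset\cdots$ be the Markov chain with transition probabilities $p(\la,\la^+)$. The partition $\la^n$ has the Plancherel distribution. Conditionally on $\la^{n+1}=\la^+$, the event $\la^n=\la$ has probability
\[
p'(\la,\la^+)=\frac{f_\la}{f_{\la^+}}=\frac1{(n+1)\,p(\la,\la^+)}.
\]
Write $X_n=X(\la^n)$.

\begin{lem}\label{lem:slow}
For $4\le n\le n'\le n+\sqrt n$,
\[
\E(X_{n'}-X_n)^2\le C(n'-n).
\]
\end{lem}
\begin{proof}
We first bound a single step from size $l$. The increment of $Z$ is
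\[
\Delta=-\log\bigl((l+1)p^2\bigr)=\log\bigl((l+1)p'^2\bigr).
\]
If $|\Delta|>2\tau$, then $p$ or $p'$ is less than $e^{-\tau}/\sqrt{l+1}$. There are at most $2\sqrt{l+1}$ ways to add a box to $\la^l$, and at most that many ways to remove one from $\la^{l+1}$. Hence $\mathbb P(|\Delta|>2\tau)\le4e^{-\tau}$. By \eqref{eq:Nt}, each $N_t$ changes by at most $4$. Thus $\E(X_{l+1}-X_l)^2\le C$ for all $l$.

Now consider the telescoping sum
\[
X_{n'}-X_n=\sum_{l=n}^{n'-1}\bigl(X_{l+1}-X_l-\DD X(\la^l)\bigr)+\sum_{l=n}^{n'-1}\DD X(\la^l).
\]
The terms of the first sum are martingale differences, so its second moment is at most $C(n'-n)$.

For the second sum, define $Y$ by \eqref{eq:Y} with $\theta=n$. Then
\[
\DD X(\la^l)=\DD Y(\la^l)-a\log\frac{l+1}n=\DD Y(\la^l)+O(n^{-1/2}).
\]
By \eqref{eq:split}, $\hat Y$ is supported in rank at most $2$. Theorems \ref{th:D}(i) and \ref{th:poisson} show that the $\mathbb P_\theta$-average of $(\DD Y)^2$ is $O(n^{-1/2})$. Every size $l\in[n,n+\sqrt n]$ has Poisson probability at least $1/(C\sqrt n)$. Therefore
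\[
\sum_{l=n}^{n'-1}\E\bigl(\DD X(\la^l)\bigr)^2\le C.
\]
By the Cauchy--Schwarz inequality, the second sum also has second moment at most $C(n'-n)$.
\end{proof}

The next lemma is the bounded case of R.~Schmidt's Tauberian theorem for Borel summation; see \cite{Har}. We include the short proof.

\begin{lem}\label{lem:tauber}
Let $(u_n)$ be a bounded sequence such that $u_{n'}-u_n\to0$ whenever $n\to\infty$ and $(n'-n)/\sqrt n\to0$. If $e^{-\theta}\sum_nu_n\theta^n/n!\to u$ as $\theta\to\infty$, then $u_n\to u$.
\end{lem}
\begin{proof}
Every sequence of values of $n$ tending to infinity has a subsequence along which $x\mapsto u_{n+\lfloor x\sqrt n\rfloor}$ converges locally uniformly to a bounded continuous function $U$. Take $\theta=n+y\sqrt n$. The central limit theorem for the Poisson law gives
\[
\int_{\mathbb R}(U(x)-u)\,e^{-(x-y)^2/2}dx=0
\]
for every real $y$. By uniqueness of the two-sided Laplace transform, $U\equiv u$. In particular $U(0)=u$.
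\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main2}]
Put $W_0=0$ and $W_n=(X_n-M(\nu)\sqrt n)/n^{1/4}$ for $n\ge1$. Let $N$ be a Poisson variable of mean $\theta$, independent of the chain, so that $\la^N$ has law $\mathbb P_\theta$. By Stirling's formula, $Y(\la^N)-X_N$ has $L^2$ norm $O(\log\theta)$. Also $\sqrt N-\sqrt\theta$ is bounded in $L^2$. Theorem \ref{th:poisson} therefore shows that
\begin{equation}\label{eq:WN}
(N/\theta)^{1/4}W_N\longrightarrow\mathcal N(0,V(\nu))
\end{equation}
in distribution, with convergence of the second moment.

Taking $\theta=n$, we find some $l\in[n,n+\sqrt n]$ with $\E W_l^2\le C$. By Lemma \ref{lem:slow}, the whole sequence $\E W_n^2$ is bounded. The same lemma then gives $\E(W_{n'}-W_n)^2\to0$ whenever $n\to\infty$ and $(n'-n)/\sqrt n\to0$.

Let $\varphi$ be a bounded Lipschitz function, or $\varphi(x)=x^2$. The sequence $u_n=\E\varphi(W_n)$ is bounded and satisfies the oscillation hypothesis of Lemma \ref{lem:tauber}. Since $\E|\sqrt{N/\theta}-1|\to0$, \eqref{eq:WN} implies that $\E u_N$ tends to the average of $\varphi$ under $\mathcal N(0,V(\nu))$. By Lemma \ref{lem:tauber}, $u_n$ has the same limit. This proves convergence in distribution and convergence of the second moment, and hence of the mean.

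The joint limit law follows from the Cram\'er--Wold theorem. Finally, $V(\nu)=0$ only if $\nu$ is constant, and this forces $a=b_1=\dots=b_r=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main1}]
Take $X=Z$ in Theorem \ref{th:main2}. It remains to evaluate $M(\omega)$. Let $\gamma$ be Euler's constant. Termwise integration and \eqref{eq:fold} give, as $\epsilon\to0$,
\[
\int_\epsilon^\pi\omega(k)\,dk=\log\frac{2\pi}\epsilon-\gamma+o(1),\qquad
\int_\epsilon^\pi\omega(k)\cos kh\,dk=-\log(\epsilon h)-\gamma+o(1).
\]
Hence $\int_0^\pi\omega(k)(1-\cos kh)\,dk=\log(2\pi h)$. Now insert the expansion
\[
\sin\frac k2=\frac4\pi\sum_{h\ge1}\frac{1-\cos kh}{4h^2-1}\qquad(0\le k\le\pi),
\]
and use $\sum_{h\ge1}(4h^2-1)^{-1}=\frac12$. This yields $M(\omega)=\kappa$.
\end{proof}

\section{Two applications}\label{sec:app}
We finish by proving the corollaries stated in the introduction. The first uses the standard argument for second order source coding, which goes back to Strassen \cite{Str}.

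\begin{proof}[Proof of Corollary \ref{cor:count}]
The isotypic component of $\la$ has dimension $f_\la^2$. So $m_n(\varepsilon)$ is the least cardinality of a set of Plancherel measure at least $\varepsilon$. For real $x$, let
\[
z=\kappa\sqrt n+\sigma xn^{1/4},\qquad\mathcal A=\{\la:|\la|=n,\ Z(\la)\le z\}.
\]
Then $|\mathcal A|\le e^z$, and the measure of $\mathcal A$ tends to $\Phi(x)$ by Theorem \ref{th:main1}. If $\Phi(x)>\varepsilon$, it follows that $m_n(\varepsilon)\le e^z$ for large $n$. If $\Phi(x)<\varepsilon$, a set of measure at least $\varepsilon$ has mass at least $\varepsilon-\Phi(x)-o(1)$ outside $\mathcal A$, where every partition has measure less than $e^{-z}$. Thus $m_n(\varepsilon)\ge(\varepsilon-\Phi(x)-o(1))e^z$. Let $x$ tend to $\Phi^{-1}(\varepsilon)$ from both sides.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:corners}]
Take $X=N_1$ in Theorem \ref{th:main2}. We have
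\[
M(\omega_1)=\frac4{\pi^2}\int_0^\pi(1-\cos k)\sin\frac k2\,dk=\frac{32}{3\pi^2}.
\]
With $x=\cos(k/2)$ and $y=\cos(k'/2)$, the integral over $k'$ in $V(\omega_1)$ is
\[
\frac8{\pi^2}\int_0^x(x^2-y^2)^2dy=\frac{64\,x^5}{15\pi^2}.
\]
Therefore
\[
V(\omega_1)=\frac{512}{15\pi^3}\int_0^\pi x^5(1-x)\,dk=\frac{512}{15\pi^3}\Bigl(\frac{16}{15}-\frac{5\pi}{16}\Bigr)=\frac{8192}{225\pi^3}-\frac{32}{3\pi^2}.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{ASS} A. Aguirre, A. Soshnikov, and J. Sumpter, Pair dependent linear statistics for C$\beta$E, \emph{Random Matrices Theory Appl.} \textbf{10}(2021).

\bibitem{BS} L. V. Bogachev and Z. Su, Gaussian fluctuations of Young diagrams under the Plancherel measure, \emph{Proc. R. Soc. A} \textbf{463}(2007), 1069--1080.

\bibitem{BOO} A. Borodin, A. Okounkov, and G. Olshanski, Asymptotics of Plancherel measures for symmetric groups, \emph{J. Amer. Math. Soc.} \textbf{13}(2000), 481--515.

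\bibitem{BO} A. Borodin and G. Olshanski, Stochastic dynamics related to Plancherel measure on partitions, \emph{Amer. Math. Soc. Transl. Ser. 2} \textbf{217}(2006), 9--21.

\bibitem{Buf} A. I. Bufetov, On the Vershik--Kerov conjecture concerning the Shannon--McMillan--Breiman theorem for the Plancherel family of measures on the space of Young diagrams, \emph{Geom. Funct. Anal.} \textbf{22}(2012), 938--975.

\bibitem{HX} G.-N. Han and H. Xiong, Difference operators for partitions and some applications, \emph{Ann. Comb.} \textbf{22}(2018), 317--346; {\tt arXiv:1508.00772}.

\bibitem{Har} G. H. Hardy, \emph{Divergent Series}, Clarendon Press, Oxford, 1949.

\bibitem{IO} V. Ivanov and G. Olshanski, Kerov's central limit theorem for the Plancherel measure on Young diagrams, in \emph{Symmetric Functions 2001}, Kluwer, Dordrecht, 2002, pp.~93--151.

\bibitem{Joh} K. Johansson, Discrete orthogonal polynomial ensembles and the Plancherel measure, \emph{Ann. of Math.} \textbf{153}(2001), 259--296.

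\bibitem{MS} J. A. Mingo and R. Speicher, Sharp bounds for sums associated to graphs of matrices, \emph{J. Funct. Anal.} \textbf{262}(2012), 2272--2288.

\bibitem{Mk} S. Mkrtchyan, Entropy of Schur--Weyl measures, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} \textbf{50}(2014), 678--713.

\bibitem{Ok} A. Okounkov, Infinite wedge and random partitions, \emph{Selecta Math.} \textbf{7}(2001), 57--81.

\bibitem{OP} A. Okounkov and R. Pandharipande, Gromov--Witten theory, Hurwitz theory, and completed cycles, \emph{Ann. of Math.} \textbf{163}(2006), 517--560.

\bibitem{Ols} G. Olshanski, Laguerre and Meixner orthogonal bases in the algebra of symmetric functions, \emph{Int. Math. Res. Not.} (2012), 3615--3679.

\bibitem{Pan} G. Panova, Polynomiality of some hook-length statistics, \emph{Ramanujan J.} \textbf{27}(2012), 349--356.

\bibitem{St} R. P. Stanley, Some combinatorial properties of hook lengths, contents, and parts of partitions, \emph{Ramanujan J.} \textbf{23}(2010), 91--105.

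\bibitem{Str} V. Strassen, Asymptotische Absch\"atzungen in Shannons Informationstheorie, in \emph{Trans. Third Prague Conf. Information Theory}, 1962, pp.~689--723.

\bibitem{VK} A. M. Vershik and S. V. Kerov, Asymptotic of the largest and the typical dimensions of irreducible representations of a symmetric group, \emph{Funct. Anal. Appl.} \textbf{19}(1985), 21--31.

\bibitem{VP} A. Vershik and D. Pavlov, Numerical experiments in problems of asymptotic representation theory, \emph{J. Math. Sci.} \textbf{168}(2010), 351--361.

\bibitem{Wat} G. N. Watson, \emph{A Treatise on the Theory of Bessel Functions}, second edition, Cambridge University Press, 1944.

\end{thebibliography}
\end{document}
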